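\documentclass[a4paper, 11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Sel}{\mathrm{Sel}^2}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
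\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fP}{\mathfrak{P}}

\title{\vspace{-\baselineskip}\sffamily\bfseries Rank one twists of elliptic curves\\ without rational $2$-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a number field $K$ and a surjective mod $2$ representation of $G_K$. We prove that the elliptic curves over $K$ with this representation all have infinitely many quadratic twists of rank exactly $1$, apart from a bounded number of twist families.
\end{abstract}

\section{Introduction}
\subsection{Ranks of quadratic twists}
An elliptic curve $E$ over a number field $K$ is expected to have infinitely many quadratic twists of rank $1$, unless parity forbids it. Over $\Q$ this follows from the theorems of Gross--Zagier and Kolyvagin together with non-vanishing results for $L$-functions, and a proof of Goldfeld's density conjecture has recently been announced \cite{OAI}. These results rest on Heegner points, which have no known substitute over a general number field. For general $K$, Mazur--Rubin \cite[Corollary 1.12]{MR} obtained rank $1$ twists when $E(K)[2] = 0$ and either $K$ has a real place or $E$ has a place of multiplicative reduction. They had to assume that $\dim \Sha[2]$ is always even.

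Koymans--Pagano \cite{KP2} and Zywina \cite{Zyw1} proved unconditionally that rank $1$ occurs over every number field. In fact, Koymans--Pagano found infinitely many rank $1$ twists for almost all curves with full rational $2$-torsion. Their method has been extended to hyperelliptic Jacobians by Koymans--Morgan \cite{KM}, and Zywina \cite{Zyw2} has realized all ranks up to $4$. These arguments require rational $2$-torsion, because they apply Kai's theorem \cite{Kai} to a discriminant that splits into linear forms.

A typical elliptic curve is of the opposite kind: its $2$-division field has Galois group $S_3$. This is the case we treat. Fix a cubic $f \in K[x]$ with Galois group $S_3$. Up to quadratic twist, the curves whose $2$-division field is the splitting field of $f$ are
$$
y^2 = f(x) \qquad \text{and} \qquad y^2 = (x - a) f(x) \quad (a \in K),
$$
and no two of these are quadratic twists of each other. The same equations with $f$ split describe the curves studied in \cite{KP2}. We begin with a consequence of our main result.

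\begin{corollary}
\label{cMain}
Let $K$ be a number field and let $\widetilde{L}/K$ be an $S_3$-extension. Outside finitely many quadratic twist families, every elliptic curve $E/K$ with $K(E[2]) = \widetilde{L}$ has infinitely many quadratic twists with $E^t(K) \cong \Z$. The number of excluded families is bounded in terms of $[K : \Q]$ alone.
\end{corollary}

Some exceptions are to be expected, as there are curves all of whose twists have even $2$-Selmer rank (see \cite{KMR}). The next condition rules this out, and under it our bound becomes absolute.

\begin{mydef}
We call $E/K$ \emph{flexible} if $K$ has a real place, or if $j(E)$ has negative valuation at some prime not dividing $2$.
\end{mydef}

\begin{theorem}
\label{tMain}
There is an absolute constant $C$ with the following property. Let $K$ be a number field and let $\widetilde{L}/K$ be an $S_3$-extension. Outside at most $C$ quadratic twist families, every flexible $E/K$ with $K(E[2]) = \widetilde{L}$ has, for each $r \in \{1, 2\}$, infinitely many $t \in K^\ast/K^{\ast 2}$ with
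$$
\mathrm{rk} \, E^t(K) > 0 \qquad \text{and} \qquad \dim_{\FF_2} \Sel(E^t/K) = r.
$$
\end{theorem}

For $r = 1$ these twists have rank $1$ and $\Sha(E^t/K)[2^\infty] = 0$. The theorem falls short of the full conjecture, which says that one may take $C = 0$. Our constant is enormous, and, as in Heath-Brown's theorem on primitive roots \cite{HB}, the proof does not locate the possible exceptions. We do not treat cyclic cubic $2$-division fields.

\subsection{Method of proof}
Let $F$ be the binary cubic form attached to $f$. Each of our curves comes with a linear form $\ell$ such that the twist by $\ell(x) F(x)$ has a rational point; twists of this shape go back to Gouv\^ea--Mazur \cite{GM}. From Koymans--Pagano \cite{KP1, KP2} we take the idea of pre-twisting. Congruence conditions on $x$ create a large Selmer group $S$, which the remaining primes dividing $\ell(x) F(x)$ must then cut down by exactly the right amount. When $F$ splits, Kai's theorem tells us what these primes are. When $F$ is irreducible it does not apply, and we make no attempt to find prime values of $F$. Two observations take the place of this input.

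Firstly, we need not know how many prime factors $F(x)$ has, provided that they impose independent conditions on $S$. A binary cubic form has level of distribution $2/3$, as in work of Greaves \cite{Gre} and Daniel \cite{Dan}. So we can force $F(x)$ to have a prime factor beyond its cube root whose Frobenius is a transposition. Such a prime costs only one dimension in the descent. The cofactor now lies below the level of distribution, and we can show that its primes are almost always independent. What survives is a subspace $S(x) \subseteq S$ over which we have no control.

Secondly, we let many curves share the same value $F(x)$ and the same space $S$. They differ only in their linear forms $\ell_1, \dots, \ell_N$. A second moment argument shows that, for most sifted $x$, \emph{every} non-zero subspace of $S$ is removed exactly by the prime factors of some $\ell_i(x)$. This applies in particular to the unknown space $S(x)$. The argument succeeds because products of several primes outnumber primes by a factor $\log N$ in our sieve, a gain familiar from work of Goldston--Graham--Pintz--Y{\i}ld{\i}r{\i}m \cite{GGPY}.

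\subsection{Applications}
The case $r = 2$ of Theorem \ref{tMain} is of interest already over $\Q$. Achenjang--Woo \cite{AW} have constructed curves over $\Q$ with full rational $2$-torsion and infinitely many twists of rank $2$. Without $2$-torsion we obtain the following.

\begin{corollary}
\label{cCorank}
Outside the $C$ excluded families, every curve in Theorem \ref{tMain} has infinitely many quadratic twists of positive rank and $2^\infty$-Selmer corank exactly $2$. Such a twist has rank exactly $2$ if the $2$-primary part of its Tate--Shafarevich group is finite.
\end{corollary}

Since $C$ is absolute, there are no exceptions in large isogeny classes.

\begin{corollary}
\label{cIsogeny}
Let $E/K$ be flexible with $\mathrm{Gal}(K(E[2])/K) \cong S_3$. If the $K$-isogeny class of $E$ contains more than $C$ distinct $j$-invariants, then $E$ has infinitely many quadratic twists of rank $1$.
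\end{corollary}

\subsection{Layout of the paper}
Section \ref{sBackground} collects what we need on descent, sieves and prime ideals. Theorem \ref{tMain} is proved in Section \ref{sSieve}. The main step is Theorem \ref{tSieve}, which reduces the problem to finding a system of local conditions, and these are constructed in Theorem \ref{tAux}. Section \ref{sCor} derives the corollaries.

\section{Background theory}
\label{sBackground}
Fix $K$ and $\widetilde{L}$, and put $n := [K : \Q]$. Let $L = K(\theta)$ be a cubic subfield of $\widetilde{L}$ with $\theta$ integral, let $f$ be the minimal polynomial of $\theta$ and let $\Delta$ be its discriminant. For $x = (c, d)$ we put $F(x) := N_{L/K}(c - \theta d)$. All elliptic curves below have $2$-division field $\widetilde{L}$, and we identify their $2$-torsion with a single $G_K$-module $M$. We write $|\fp|$ for the absolute norm of an ideal. Dimensions are taken over $\FF_2$.

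\subsection{Rational points}
For $E : y^2 = g(x)$ we take $E^t : t y^2 = g(x)$.

\begin{lemma}
\label{lPoint}
For each $E$ there is a non-zero linear form $\ell$ over $O_K$ such that $E^{\ell(x) F(x)}(K) \neq 0$ whenever $x \in K^2$ and $\ell(x) \neq 0$. Curves with proportional linear forms are quadratic twists of each other.
\end{lemma}

\begin{proof}
Take $g$ monic, with root $\eta \in L - K$. Since $1, \theta, \eta, \eta\theta$ are linearly dependent over $K$, we may write $\eta = (a\theta + b)/(a'\theta + b')$, and $D := ab' - a'b \neq 0$. For $\xi := (ac + bd)/(a'c + b'd)$ we have
$$
\xi - \eta = \frac{D (c - \theta d)}{(a'c + b'd)(a'\theta + b')}.
$$
Taking norms shows that $g(\xi) \in \ell(x) F(x) K^{\ast 2}$ for $\ell(x) := D \, N_{L/K}(a'\theta + b') (a'c + b'd)$. We scale $\ell$ by a square to make it integral. Up to scaling, $\ell$ determines the plane $(K + K\theta)/(a'\theta + b') = K + K\eta$. It therefore determines $\eta$ up to an affine substitution over $K$, and so $E$ up to quadratic twist.
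\end{proof}

\begin{lemma}
\label{lTorsion}
The group $E^t(K)$ is torsion-free for all but finitely many $t \in K^\ast/K^{\ast 2}$.
\end{lemma}

\begin{proof}
Combine \cite[Lemma 2.1]{KP2} with $E^t(K)[2] = 0$.
\end{proof}

\subsection{Selmer groups}
\label{ssSelmer}
Let $\Sigma$ be a finite set of places containing the infinite places, the primes dividing $2\Delta$ and the primes of bad reduction of $E$. For $\fp \notin \Sigma$ put
$$
W_\fp := H^1_{\mathrm{nr}}(K_\fp, M) \cong M/(\mathrm{Frob}_\fp - 1)M.
$$
As in \cite{KMR}, we call $\dim W_\fp$ the \emph{width} of $\fp$. It equals $0$, $1$ or $2$ according as Frobenius has order $3$, $2$ or $1$ in $S_3$. The number $\varrho(\fp)$ of roots of $f$ modulo $\fp$ is then $0$, $1$ or $3$ respectively.

For $t \in K_v^\ast$ let $\cL_v(E^t) \subseteq H^1(K_v, M)$ be the image of the local Kummer map. We use the following known facts.

\begin{enumerate}
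\item[$(L1)$] The spaces $\cL_v(E^t)$ and $W_\fp$ are their own annihilators under the local Tate pairing. The local pairings of two global classes sum to zero.
\item[$(L2)$] Let $\fp \notin \Sigma$. Then $\cL_\fp(E^t) = W_\fp$ if $v_\fp(t)$ is even, and $\cL_\fp(E^t) \cap W_\fp = 0$ if $v_\fp(t)$ is odd \cite[Lemmas 2.10 and 2.11]{MR}.
\item[$(L3)$] There are quadratic forms $q_{E, v}$ on $H^1(K_v, M)$ which induce the Tate pairings, vanish on $\cL_v(E^t)$ for every $t$, and sum to zero on global classes. See \cite[Section 4]{PR} and \cite[Lemma 5.2]{KMR}.
\item[$(L4)$] Let $\fp \notin \Sigma$, and suppose that all classes in $H^1(K, M)$ unramified outside $\Sigma$ are trivial at $\fp$. By Poitou--Tate duality, the classes that are trivial on $\Sigma$ and unramified outside $\Sigma \cup \{\fp\}$ then surject onto $H^1(K_\fp, M)/W_\fp$.
\end{enumerate}

For $t = (t_v)_{v \in \Sigma} \in \prod_{v \in \Sigma} K_v^\ast$ we define the finite group
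$$
S_\Sigma(E, t) := \{\sigma \in H^1(K, M) : \sigma \text{ is unramified outside } \Sigma, \ \res_v \, \sigma \in \cL_v(E^{t_v}) \text{ for } v \in \Sigma\}.
$$
The next lemma is a variant of \cite[Proposition 3.3]{MR}.

\begin{lemma}
\label{lDescent}
Let $t \in K^\ast$, and let $W(t)$ be the direct sum of the $W_\fp$ over all $\fp \notin \Sigma$ with $v_\fp(t)$ odd. If restriction $S_\Sigma(E, t) \to W(t)$ is injective, then
$$
\dim \Sel(E^t/K) \leq \dim W(t) - \dim S_\Sigma(E, t).
$$
\end{lemma}

\begin{proof}
The Tate pairings give a map from $\Sel(E^t/K)$ to the dual of $W(t)$. By $(L1)$ and $(L2)$, a class in its kernel is trivial at all primes occurring in $W(t)$ and lies in $S_\Sigma(E, t)$, so it is zero. At every other place $\Sel(E^t/K)$ and $S_\Sigma(E, t)$ obey the same local condition. Hence the image of our map annihilates the image of $S_\Sigma(E, t)$, again by $(L1)$.
\end{proof}

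\begin{lemma}
\label{lCheb}
Let $S \subseteq H^1(K, M)$ be a finite subgroup and let $e \in \{1, 2\}$. As $\fp$ runs through the primes of width $e$, the kernel of $\res_\fp : S \to W_\fp$ is distributed like the kernel of a uniformly random linear map $S \to \FF_2^e$.
\end{lemma}

\begin{proof}
The field cut out by $M$ and the cocycles in $S$ has Galois group $\mathrm{Hom}(S, M) \rtimes \mathrm{Aut}(M)$ over $K$, by the proof of \cite[Lemma 3.5]{MR}. If $\mathrm{Frob}_\fp = (h, \tau)$, then $\res_\fp$ is $h$ modulo $(\tau - 1)M$. Now apply the Chebotarev density theorem.
\end{proof}

\subsection{Parity}
\begin{lemma}
\label{lParity}
There are functions $\epsilon_v : K_v^\ast/K_v^{\ast 2} \to \FF_2$, depending on $E$, such that for all $t \in K^\ast$
$$
\dim \Sel(E^t/K) \equiv \dim \Sel(E/K) + \sum_{v \in \Sigma} \epsilon_v(t) \bmod 2.
$$
The function $\epsilon_v$ is non-constant if $v$ is real or an odd prime of split multiplicative reduction.
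\end{lemma}

\begin{proof}
Let $\delta_v(t)$ be the dimension of $E(K_v)$ modulo norms from $E(K_v(\sqrt{t}))$. By Kramer's congruence \cite[Theorem 2.7]{MR}, the two Selmer ranks differ by $\sum_v \delta_v(t)$ modulo $2$. Put $\epsilon_v(t) := \delta_v(t) + (\Delta, t)_v$, with the Hilbert symbol written additively. By Hilbert reciprocity the sum over all places is unchanged. For $v \notin \Sigma$ both terms vanish if $v(t)$ is even, and both are congruent to the width of $v$ if $v(t)$ is odd \cite[Lemmas 2.10 and 2.11]{MR}. This proves the formula.

We always have $\epsilon_v(1) = 0$. If $v$ is real, then $\delta_v(-1) = 1$ exactly when $\Delta > 0$, so $\epsilon_v(-1) = 1$. If $E$ is a Tate curve at $v$ with parameter $q$ and $t$ is a non-square unit, then $\delta_v(t) = 1$ exactly when $v(q)$ is even. As $(\Delta, t)_v \equiv v(q) \bmod 2$, we get $\epsilon_v(t) = 1$.
\end{proof}

\subsection{Sieves and prime ideals}
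We use the fundamental lemma with explicit dependence on the dimension.

\begin{lemma}
\label{lFund}
Let $\kappa \geq 1$, $z \geq 2$, and $D = z^\tau$ with $\tau \geq 9\kappa + 1$. Let $P$ be a product of distinct prime ideals of norm less than $z$ in a number field. There are $\lambda^\pm_\fe \in [-1, 1]$, supported on $\fe \mid P$ with $|\fe| \leq D$, such that for every ideal $\mathfrak{a}$
$$
\sum_{\fe \mid \mathfrak{a}} \lambda^-_\fe \leq \mathbf{1}_{(\mathfrak{a}, P) = 1} \leq \sum_{\fe \mid \mathfrak{a}} \lambda^+_\fe.
$$
Suppose that $g$ is multiplicative, that $0 \leq g(\fp) < 1$, and that
\begin{equation}
\label{eDim}
\prod_{\fp \mid P, \ a \leq |\fp| < b} (1 - g(\fp))^{-1} \leq 2 \left(\frac{\log b}{\log a}\right)^\kappa \qquad \text{for } 2 \leq a < b.
\end{equation}
Then $\sum_\fe \lambda^\pm_\fe g(\fe) = (1 + \vartheta^\pm) \prod_{\fp \mid P} (1 - g(\fp))$ with $|\vartheta^\pm| \leq 2^{10} e^{9\kappa - \tau}$.
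\end{lemma}

\begin{proof}
This is the $\beta$-sieve, see \cite[Lemma 6.8]{FI}. The proof uses only the sizes of the primes and the bound \eqref{eDim}, so it applies to prime ideals ordered by norm.
\end{proof}

Let $X$ be a large real number and put $H := X^n$. For non-zero $y \in O_K$, let $\fd(y)$ be the part of $yO_K$ prime to $\Sigma$. A \emph{cell} is a set
$$
\cC = \{y \in O_K : y \equiv y_0 \bmod \fm', \ y \in X \mathcal{D}\}.
$$
Here $\mathcal{D} \subseteq (K \otimes \R)^\ast$ is a fixed closed cube, and $\fm'$ is a fixed ideal supported on $\Sigma$, such that the congruence determines the valuation and the square class of $y$ at all finite places of $\Sigma$. Let $\chi$ be the quadratic character of $K(\sqrt{\Delta})/K$. By Hilbert reciprocity, $\chi(\fd(y))$ depends only on the square classes of $y$ at $\Sigma$, so it has a constant value $\chi(\cC)$ on $\cC$. Let $c_\Sigma$ be the residue at $1$ of $\zeta_K$ with the Euler factors at $\Sigma$ removed.

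\begin{lemma}
\label{lHecke}
Uniformly for ideals $\fr$ prime to $\Sigma$ with $|\fr| \leq H^{1/2}$, the proportion of $y \in \cC$ for which $\fd(y)\fr^{-1}$ is a prime of width at most $1$ equals
$$
\left(\frac{5 - \chi(\cC)\chi(\fr)}{6} + o(1)\right) \frac{1}{c_\Sigma \, |\fr| \log(H/|\fr|)}.
$$
\end{lemma}

\begin{proof}
Subdivide $\mathcal{D}$ so that no two of its points differ by a unit. Let $J$ be the id\`ele class group of $K$ modulo the open group of finite unit id\`eles preserving the congruence. Then $y \mapsto \fd(y)\fr^{-1}$ identifies the multiples of $\fr$ in $\cC$ with the integral ideals prime to $\Sigma$ whose class lies in a translate of a fixed Jordan measurable subset of $J$. There are $(1 + o(1)) \# \cC/|\fr|$ such ideals, and their norms are of order $H/|\fr|$.

By Hecke's equidistribution theorem \cite[Chapter XV]{Lang}, the proportion of primes among them is $(1 + o(1))/(c_\Sigma \log(H/|\fr|))$. This is uniform in the translate, since the norm one part of $J$ is compact. The same asymptotic holds if each prime $\fq$ is counted with weight $\varrho(\fq)$. To see this, apply Hecke's theorem in $L$ and take norms to $K$. The norm is surjective on id\`ele classes, because $L/K$ has no non-trivial abelian subextension. Finally, the indicator function of width at most $1$ is $7/6 - \chi(\fq)/6 - \varrho(\fq)/3$, and $\chi(\fq) = \chi(\cC)\chi(\fr)$.
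\end{proof}

\section{Sieving many curves at once}
\label{sSieve}
We now prove Theorem \ref{tMain}. Theorem \ref{tSuitable} reduces it to finding suitable twists. Theorem \ref{tSieve} finds them, for one curve out of many, from an auxiliary datum. Theorem \ref{tAux} supplies that datum. Throughout, we fix $r \in \{1, 2\}$ and put $s := 3000$.

\subsection{Reduction steps}
\begin{mydef}
We call $t \in K^\ast/K^{\ast 2}$ \emph{suitable} for $E$ if
\begin{enumerate}
\item[$(P1)$] $\dim \Sel(E^t/K) \equiv r \bmod 2$;
\item[$(P2)$] for some $\Sigma$ as in Subsection \ref{ssSelmer}, the map $S_\Sigma(E, t) \to W(t)$ is injective and its cokernel has dimension at most $2$;
\item[$(P3)$] $E^t(K) \neq 0$.
\end{enumerate}
\end{mydef}

\begin{theorem}
\label{tSuitable}
All but finitely many suitable $t$ satisfy $\mathrm{rk} \, E^t(K) > 0$ and $\dim \Sel(E^t/K) = r$.
\end{theorem}

\begin{proof}
The rank is positive by $(P3)$ and Lemma \ref{lTorsion}. By $(P2)$ and Lemma \ref{lDescent}, the Selmer group therefore has dimension $1$ or $2$, and $(P1)$ decides which.
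\end{proof}

Let $E_1, \dots, E_N$ lie in distinct quadratic twist families. Let $\ell_1, \dots, \ell_N$ be the pairwise non-proportional forms from Lemma \ref{lPoint}, and put $t_i := \ell_i F$.

\begin{mydef}
An \emph{auxiliary datum} for $E_1, \dots, E_N$ consists of a finite set of places $\Sigma$ and points $x_v \in K_v^2$ for $v \in \Sigma$, integral when $v$ is finite and with all $t_i(x_v) \neq 0$, such that
\begin{enumerate}
\item[$(K1)$] $\Sigma$ is as in Subsection \ref{ssSelmer} for each $E_i$ and contains all primes of norm at most $N + 3$, and the form $F \ell_1 \cdots \ell_N$ is separable modulo every $\fp \notin \Sigma$;
\item[$(K2)$] for each $i$ we have $\dim \Sel(E_i^t/K) \equiv r \bmod 2$ whenever $t \in t_i(x_v) K_v^{\ast 2}$ for all $v \in \Sigma$;
\item[$(K3)$] the groups $S_\Sigma(E_i, (t_i(x_v))_v)$ are all equal to one space $S$, and $\dim S = s$.
\end{enumerate}
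\end{mydef}

\begin{theorem}
\label{tSieve}
There is an absolute constant $N$ such that, if $E_1, \dots, E_N$ admit an auxiliary datum, then some $E_i$ has infinitely many suitable twists.
\end{theorem}

\begin{proof}
We first sift out small primes and establish a level of distribution for $F$. We use it to find many $x$ for which the primes of $F(x)$ are independent on $S$. We then show that the linear forms behave pairwise independently, and conclude by a second moment argument.

\subsubsection*{Construction of the sifted set}
We take $N$ larger than various absolute constants, and then let $X \to \infty$. Put
$$
u := 10^4 N, \qquad H := X^n, \qquad z := H^{1/u}, \qquad Z := H^{1/200}.
$$
Constants implied by $O(\cdot)$ are \emph{absolute}. Constants implied by $\ll$, and the rate of decay in $o(1)$, may depend on all data other than $X$.

By $(K1)$, each $\fp \notin \Sigma$ admits an integral point $x_\fp$ at which all $t_i$ are units. Adjoining it preserves $(K1)$--$(K3)$, by $(L2)$. So we may assume that $\Sigma$ contains all primes up to any fixed bound. By Mertens' theorem for $K$, we can choose this bound so large that
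\begin{equation}
\label{eTail}
\sum_{\fp \notin \Sigma} N^2 |\fp|^{-2} \leq e^{-N},
\end{equation}
and that \eqref{eDim} holds with $\kappa := 4N + 12$ for every $g$ satisfying $0 \leq g(\fp) \leq \kappa/|\fp|$ on the primes outside $\Sigma$. By the \emph{first sieve} we mean Lemma \ref{lFund} with this $\kappa$, the primes $\fp \notin \Sigma$ of norm less than $z$, and level $H^{1/100}$. Here $\tau = 100N$, so its relative error is $O(e^{-N})$.

Choose an ideal $\fm$ supported on $\Sigma$, a point $x_0 \in O_K^2$, and a closed ball $\Omega \subseteq (K \otimes \R)^2$ around $(x_v)_{v \mid \infty}$. Put
$$
\cX := \{x \in O_K^2 : x \equiv x_0 \bmod \fm, \ x \in X\Omega\}.
$$
We make these choices so that $F$ and the $\ell_i$ map $\Omega$ into $(K \otimes \R)^\ast$, and so that the following holds for all $x \in \cX$ and $v \in \Sigma$: the ratios $F(x)/F(x_v)$ and $\ell_i(x)/\ell_i(x_v)$ are squares in $K_v$, and are units if $v$ is finite.

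Let $R_0(x)$ be the indicator function of the event that $F(x)$ has no prime factor outside $\Sigma$ of norm less than $z$. Define $R_i(x)$ in the same way with $\ell_i(x)$ in place of $F(x)$. Let $\cY \subseteq \cX$ be the set where $R_0 R_1 \cdots R_N = 1$, and let $\PP$ be the uniform probability measure on $\cY$.

Let $\cP$ be the set of primes of $L$ that have degree one over $K$ and do not lie above $\Sigma$. For $x = (c, d) \in \cX$, let $\fA(x)$ be the part of $(c - \theta d)O_L$ prime to $\Sigma$, so that $|\fA(x)| \ll H^3$. Call $x$ \emph{primitive} if $c$ and $d$ are coprime outside $\Sigma$. In that case the primes dividing $\fA(x)$ belong to $\cP$ and lie over distinct primes of $K$, and $F(x)$ is coprime to each $\ell_i(x)$ outside $\Sigma$. Call $x$ \emph{clean} if $F(x)$ is squarefree outside $\Sigma$. Clean points are primitive.

\subsubsection*{The level of distribution}
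\begin{lemma}
\label{lLevel}
We have $\PP(x \text{ is clean}) = 1 - o(1)$ and
$$
\sum_{|\fB| \leq H^{19/10}} \left| \PP(\fB \text{ divides } \fA(x)) - \frac{1}{|\fB|} \right| = O(u e^{-N}),
$$
where $\fB$ runs through the squarefree products of primes in $\cP$ of norm at least $z$.
\end{lemma}

\begin{proof}
Put $\Lambda_\fB := \{(c, d) \in O_K^2 : c - \theta d \in \fB\}$. If the primes of $\fB$ lie over distinct primes of $K$, this $O_K$-module has index $|\fB|$. We call such a $\fB$ \emph{regular} if $\Lambda_\fB$ has no non-zero vector of length at most $|\fB|^{1/n} X^{-39/40}$, and \emph{irregular} otherwise.

Let $\fB$ be regular, and let $\mu_1 \leq \dots \leq \mu_{2n}$ be the successive minima of $\Lambda_\fB$. Among $n + 1$ vectors independent over $\Q$, two are independent over $K$. Multiplying these by an integral basis gives $\mu_{2n} \ll \mu_{n+1}$. Minkowski's second theorem now yields $\mu_1^n \mu_{2n}^n \ll |\fB|$, so $\mu_{2n} \ll X^{39/40}$.

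If $\fe$ is a modulus of the first sieve, then $\fm\fe$ contains a non-zero element of size $\ll X^{1/100}$. Hence $\fm\fe\Lambda_\fB$ has a fundamental domain of diameter $\ll X^{99/100}$, and each of its cosets has the expected number of points in $X\Omega$, with relative error $\ll X^{-1/100}$. The proportion of $x \bmod \fp$ at which $F\ell_1 \cdots \ell_N$ vanishes is some $g(\fp) \leq (N + 3)/|\fp|$. Summing the errors over $\fe$ loses only a power of $\log X$, so the first sieve gives
$$
\#(\cY \cap \Lambda_\fB) = (1 + O(e^{-N})) \frac{\# \cX}{|\fB|} \prod_{\fp \notin \Sigma, \ |\fp| < z} (1 - g(\fp)).
$$
The case $\fB = (1)$ shows that $\# \cY = H^{2 + o(1)}$. Since $\sum_\fB 1/|\fB| = O(u)$, the regular ideals contribute $O(ue^{-N})$ to the sum in the lemma.

For the remaining terms, we claim that every $O_K$-submodule $\Lambda \subseteq O_K^2$ of index $B$ satisfies
\begin{equation}
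\label{eCrude}
\#\{x \in \cX \cap \Lambda : x \text{ primitive}\} \ll H^2/B + 1.
\end{equation}
If two of these points are independent over $K$, then all successive minima of $\Lambda$ are $\ll X$, and the count is $\ll H^2/B$. Otherwise the points are proportional. The factors of proportionality are then units, by primitivity and because $\ell_1(x)$ has fixed valuations at $\Sigma$. They are bounded at all infinite places by our choice of $\Omega$, so their number is $\ll 1$. This proves \eqref{eCrude}.

The number of imprimitive points in $\cY$ is $\ll \sum_{|\fp| \geq z} H^2/|\fp|^2 \ll H^2/z$. A primitive point of $\cY$ that is not clean lies in $\Lambda_{\fP^2}$ for some $\fP \in \cP$ with $z \leq |\fP| \ll H^{3/2}$. By \eqref{eCrude} there are $\ll H^2/z + H^{3/2}$ such points. This proves the first assertion. Each $\fA(x)$ has $\ll 1$ divisors $\fB$, so we may ignore the points that are not clean.

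An ideal $\fB$ with two primes over the same prime of $K$ divides no $\fA(x)$ with $x$ clean, and the sum of $1/|\fB|$ over these ideals is $o(1)$. Finally, consider the irregular $\fB$ with $B < |\fB| \leq 2B$. Each divides $c - \theta d$ for one of $\ll B^2 H^{-39/20}$ short non-zero vectors $(c, d)$. By the divisor bound, there are at most $B^2 H^{-39/20 + o(1)}$ such ideals. By \eqref{eCrude} they contribute at most $B H^{-39/20 + o(1)} \leq H^{-1/20 + o(1)}$. Summing over dyadic $B$ completes the proof.
\end{proof}

\subsubsection*{The primes dividing the cubic form}
Call $x \in \cY$ \emph{rough} if $\fA(x)$ has no prime factor in $\cP$ of norm less than $Z$. A prime $\fP \in \cP$ inherits a width and a map $S \to W_\fp$ from the prime $\fp$ below it. We call a product $\fB$ of primes in $\cP$ \emph{independent} if
\begin{equation}
\label{eResB}
S \longrightarrow \bigoplus_{\fP \mid \fB} W_\fp
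\end{equation}
is surjective. We call $x$ \emph{good} if it is clean and rough, and $\fA(x) = \fP_0 \fB$ with $\fP_0$ of width $1$ and $\fB$ independent. For each good $x$ we fix such a factorization and let $S(x)$ be the kernel of \eqref{eResB}. Since $\fA(x)$ has at most $600$ prime factors, $\dim S(x) \geq s - 1200 > 0$. Put
$$
U := \prod_{\fP \in \cP, \ z \leq |\fP| < Z} \left(1 - \frac{1}{|\fP|}\right) = \frac{200 + o(1)}{u}.
$$

\begin{lemma}
\label{lGood}
We have $\PP(x \text{ is good}) \geq U/100$.
\end{lemma}

\begin{proof}
By the \emph{second sieve} we mean Lemma \ref{lFund} for the primes occurring in $U$, with $g(\fP) = 1/|\fP|$, dimension $1$ and level $H^{1/10}$. Here $\tau = 20$, so $|\vartheta^\pm| \leq 1/2$. Let $\fB$ be a squarefree product of primes in $\cP$ of norm at least $Z$, with $|\fB| \leq H^{9/5}$. The second sieve and Lemma \ref{lLevel} give
\begin{equation}
\label{eSecond}
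\left| \PP(x \text{ is rough and } \fB \text{ divides } \fA(x)) - \frac{U}{|\fB|} \right| \leq \frac{U}{2|\fB|} + e_\fB, \qquad \sum_\fB e_\fB = O(ue^{-N}).
\end{equation}

We first apply this to the primes $\fP_0 \in \cP$ of width $1$ with $H^{5/4} \leq |\fP_0| \leq H^{3/2}$. Their reciprocal norms sum to $\frac{1}{2} \log \frac{6}{5} + o(1) > 0.09$, and at most two of them divide a given $\fA(x)$. So, with probability at least $U/50 - O(ue^{-N})$, the point $x$ is clean and rough and $\fA(x) = \fP_0 \fB$ for such a $\fP_0$. The cofactor satisfies $|\fB| \ll H^{7/4}$, so it too lies in the range of \eqref{eSecond}.

It remains to discard the dependent cofactors. A random linear map from $S$ to a space of dimension at most $2k$ fails to be surjective with probability at most $4^k 2^{-s}$. Whether $\fP_1 \cdots \fP_k$ is independent depends only on the widths and the kernels attached to the $\fP_j$. Moreover, the sum of $1/|\fP|$ over $Z \leq |\fP| \leq H^2$ is $\log 400 + o(1) < 6$. Hence Lemma \ref{lCheb} gives
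$$
\sum_{\fB \text{ dependent}} \frac{1}{|\fB|} \leq \sum_{k \leq 600} 6^k 4^k 2^{-s} < 2^{-200}.
$$
By \eqref{eSecond} we lose probability at most $2^{-199} U + O(ue^{-N})$. Since $u^2 e^{-N} \to 0$, the lemma follows for large $N$.
\end{proof}

Let $\nu(x) := \sum_{\fE \mid \fA(x)} \lambda^+_\fE \geq 0$ be the upper bound weight of the second sieve, and put $U^+ := \sum_\fE \lambda^+_\fE/|\fE| \in [U/2, 3U/2]$. On $\cX$ we define
$$
\omega := \nu R_0 R_1 \cdots R_N.
$$
Then $\omega(x) \geq 1$ for all rough $x$, and Lemma \ref{lLevel} gives
\begin{equation}
\label{eMass}
\sum_{x \in \cX} \omega(x) \leq 2 U \cdot \# \cY.
\end{equation}
We write $\PP_\omega$ and $\EE_\omega$ for probability and expectation under the measure proportional to $\omega$.

\subsubsection*{The primes dividing the linear forms}
Fix a subspace $S' \subseteq S$ of dimension $k \geq 1$ and a basis $\phi_1, \dots, \phi_k$ of its dual. Let $\mathcal{R}$ be the set of products $\fr_1 \cdots \fr_k$ of primes of width $1$ with
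$$
z \leq |\fr_j| \leq H^{1/(2s)}, \qquad \res_{\fr_j}|_{S'} = \phi_j.
$$
Let $B_i(x)$ be the indicator function of the event that $\fd(\ell_i(x)) = \fr\fq$, with $\fr \in \mathcal{R}$ and $\fq$ a prime of width at most $1$. In this case $|\fq| \gg H^{1/2}$, so the factorization is unique and squarefree, and $B_i \leq R_i$.

By Mertens' theorem,
$$
V := \prod_{\fp \notin \Sigma, \ |\fp| < z} \left(1 - \frac{1}{|\fp|}\right) = \frac{e^{-\gamma} + o(1)}{c_\Sigma \log z}.
$$
View $R_i$ and $B_i$ as functions of $y = \ell_i(x)$. Consider any cell whose square classes at $\Sigma$ are those of the $\ell_i(x_v)$. On it, $R_i$ has mean $(1 + O(e^{-N}))V$ by the first sieve. By Lemma \ref{lHecke}, $B_i$ has mean $(1 + o(1)) p_i V$, where
$$
p_i := c_i e^\gamma \sum_{\fr \in \mathcal{R}} \frac{\log z}{|\fr| \log(H/|\fr|)}.
$$
The constant $c_i \in \{2/3, 1\}$ depends neither on the cell nor on $\fr$, since $\chi(\fr) = (-1)^k$. Lemma \ref{lCheb} gives
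$$
\sum_{\fr \in \mathcal{R}} \frac{1}{|\fr|} = \left(2^{-k-1} \log \frac{u}{2s}\right)^k + o(1).
$$
We have $c_i e^\gamma > 1$ and $u/(2s) > N$. Using also $B_i \leq R_i$, we find for large $N$ that
\begin{equation}
\label{ep}
\frac{1}{u} \leq p := \frac{\log N}{2^{s+1} u} \leq p_i \leq 2.
\end{equation}
The essential point is that $Np \to \infty$ as $N \to \infty$.

The proof of the next lemma is a weighted Cauchy--Schwarz argument of the kind used by Green--Tao \cite{GT}.

\begin{lemma}
\label{lPairs}
For $i \neq j$ we have
$$
\EE_\omega B_i = p_i + O(ue^{-N/4}), \qquad \EE_\omega B_i B_j = p_i p_j + O(ue^{-N/4}).
$$
\end{lemma}

\begin{proof}
We use $(y, y') := (\ell_i(x), \ell_j(x))$ as coordinates. Put
$$
V_0 := \prod_{\fp \notin \Sigma, \ |\fp| < z} \left(1 - \frac{1}{|\fp|}\right)^{\varrho(\fp)}, \qquad \Psi := \frac{\nu R_0}{U^+ V_0} \prod_{\substack{1 \leq h \leq N \\ h \neq i, j}} \frac{R_h}{V}, \qquad \rho := \frac{R_i}{V}, \qquad \rho' := \frac{R_j}{V}.
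$$
Then $\omega$ is a constant multiple of $\Psi(y, y') \rho(y) \rho'(y')$. So it suffices to show, for $b \in \{1, B_i\}$ and $b' \in \{1, B_j\}$, that the mean of $\Psi \rho \rho' b b'$ on $\cX$ is $1$, $p_i$, $p_j$ or $p_i p_j$ as appropriate, up to $O(ue^{-N/4})$.

The determinant of our change of coordinates is a unit outside $\Sigma$. Hence the class $x_0 \bmod \fm$ becomes a finite union of products of residue classes modulo an ideal supported on $\Sigma$. The image of $\Omega$ can be approximated arbitrarily well, from inside and from outside, by unions of products of cubes. As our functions are non-negative, we may therefore work on a product of cells $\cC \times \cC'$. There $\rho \rho' b b'$ has the required mean, so we must bound the mean $I$ of $(\Psi - 1) \rho \rho' b b'$.

Applying Cauchy--Schwarz in $y$ and then in the two resulting copies of $y'$ gives
\begin{equation}
\label{eCS}
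I^4 \leq (\EE \rho)^2 (\EE \rho')^2 \cdot \EE \Bigg[ \rho(y_0) \rho(y_1) \rho'(y_0') \rho'(y_1') \prod_{\alpha, \beta \in \{0, 1\}} \big(\Psi(y_\alpha, y'_\beta) - 1\big) \Bigg],
\end{equation}
where $y_0, y_1 \in \cC$ and $y_0', y_1' \in \cC'$ are uniform and independent. We claim that every $A \subseteq \{0, 1\}^2$ satisfies
\begin{equation}
\label{eForms}
\EE \Bigg[ \rho(y_0) \rho(y_1) \rho'(y_0') \rho'(y_1') \prod_{(\alpha, \beta) \in A} \Psi(y_\alpha, y'_\beta) \Bigg] = 1 + O(u^4 e^{-N}).
\end{equation}
Granting this, the main terms cancel when we expand the product in \eqref{eCS}, and $I = O(ue^{-N/4})$.

To prove \eqref{eForms}, expand each factor $\nu$. This gives a sum over tuples $(\fE_{\alpha\beta})_{(\alpha, \beta) \in A}$ whose norms have product at most $H^{2/5}$. The four variables are equidistributed modulo every ideal of $K$ prime to $\Sigma$ of norm at most $H^{1/2}$, with relative error $\ll X^{-1/2}$. So for each tuple we can detect the remaining conditions with the first sieve.

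At a prime $\fp \notin \Sigma$ of norm less than $z$, we exclude the zeros of
$$
m_\fp := 4 + \# A \cdot (N - 2 + \varrho(\fp))
$$
linear forms in $y_0, y_1, y_0', y_1'$, together with at most four subspaces of codimension two. These forms are pairwise non-proportional. Indeed, by $(K1)$, the $\ell_h$ with $h \neq i, j$ and the linear factors of $F \bmod \fp$ are pairwise non-proportional, and each involves both $y$ and $y'$. The excluded proportion is thus at most $\kappa/|\fp|$, and the remaining proportion is
$$
(1 - 1/|\fp|)^{m_\fp} \left(1 + O(N^2 |\fp|^{-2})\right).
$$
By \eqref{eTail} and our normalizations, the left side of \eqref{eForms} therefore equals
$$
\sum_{(\fE_{\alpha\beta})} (1 + O(e^{-N})) \, \delta\big((\fE_{\alpha\beta})\big) \prod_{(\alpha, \beta) \in A} \lambda^+_{\fE_{\alpha\beta}},
$$
where $\delta$ is the density of the simultaneous conditions $\fE_{\alpha\beta} \mid \fA(y_\alpha, y'_\beta)$.

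Each prime factor of each $\fE_{\alpha\beta}$ imposes one linear equation modulo the prime $\fp$ below it, and different equations modulo $\fp$ are again non-proportional. So the local factor of $\delta$ is $1/|\fp|$ if there is one equation at $\fp$, and at most $1/|\fp|^2$ if there are several. It follows that the sum of all the $\delta$ is at most
$$
\prod_{z \leq |\fp| < Z} \left(1 + \frac{4\varrho(\fp)}{|\fp|} + O(|\fp|^{-2})\right) = O(u^4).
$$
It also follows that replacing $\delta$ by $\prod 1/|\fE_{\alpha\beta}|$ changes our sum by $\ll 1/z$. Here we have suppressed the normalizing factor $(U^+)^{-\# A}$. With it, the main term becomes exactly $1$, and the error from the first sieve becomes $O(u^8 e^{-N'})$, where $e^{-N'}$ denotes the relative error of that sieve and of the Euler product. The sieve itself has relative error $2^{10} e^{9\kappa - 100N} = O(e^{-2N})$, which is acceptable because $u^4 = O(e^N)$. The Euler product does not depend on the tuple, so by \eqref{eTail} it only multiplies the whole sum by $1 + O(e^{-N})$. This proves \eqref{eForms}.
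\end{proof}

Put $T := \sum_i B_i/p_i$. Lemma \ref{lPairs} and \eqref{ep} give
$$
\EE_\omega (T - N)^2 \leq N/p + O(N^2 u^3 e^{-N/4}).
$$
By Chebyshev's inequality,
\begin{equation}
\label{eCheby}
\PP_\omega(B_1 = \dots = B_N = 0) \leq \frac{10^4 \cdot 2^{s+1}}{\log N} + O(u^3 e^{-N/4}).
\end{equation}

\subsubsection*{Verification of $(P1)$, $(P2)$ and $(P3)$}
There are at most $2^{s^2}$ subspaces $S'$. We fix the absolute constant $N$ so large that the right side of \eqref{eCheby} is less than $2^{-s^2}/200$. By \eqref{eMass}, fewer than $U \cdot \# \cY/100$ rough points then have $B_1 = \dots = B_N = 0$ for some non-zero $S'$. Comparing with Lemma \ref{lGood}, we find a good point $x$ and an index $i$ such that $B_i(x) = 1$ for the subspace $S' = S(x)$.

We show that $t := \ell_i(x) F(x)$ is suitable for $E_i$. Property $(P1)$ follows from $(K2)$, and $(P3)$ from Lemma \ref{lPoint}. For $(P2)$, note that $S_\Sigma(E_i, t) = S$ by $(K3)$. Since $x$ is clean, the part of $t$ prime to $\Sigma$ is the squarefree ideal
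$$
N_{L/K}(\fP_0) \cdot N_{L/K}(\fB) \cdot \fr_1 \cdots \fr_k \cdot \fq, \qquad k = \dim S(x).
$$
A class of $S$ that is trivial at the primes below $\fB$ lies in $S(x)$. If it is also trivial at $\fr_1, \dots, \fr_k$, it is zero. So $S \to W(t)$ is injective. As \eqref{eResB} is surjective, the widths of the primes of $\fB$ sum to $s - k$. Hence
$$
\dim W(t) \leq 1 + (s - k) + k + 1 = s + 2,
$$
which is $(P2)$.

For every large $X$ we have thus found a suitable twist of some $E_i$ that ramifies at a prime of norm at least $Z$. One index $i$ occurs for arbitrarily large $X$, and the theorem follows.
\end{proof}

\subsection{Construction of an auxiliary datum}
\begin{theorem}
\label{tAux}
Let $N \geq 1$. From any $4N$ distinct quadratic twist families of flexible curves, one can choose $N$ curves, in distinct families, that admit an auxiliary datum.
\end{theorem}

\begin{proof}
We first arrange the parities. We then create common classes using primes that divide $F$. Finally, we remove all other classes using primes that divide a single $\ell_i$.

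\subsubsection*{Arranging the parities}
For each family, choose a member $E_i$ and a place $v_i$ that is either real or an odd prime of split multiplicative reduction for $E_i$. Flexibility makes this possible. Choose the forms $\ell_i$, and a set $\Sigma$ satisfying $(K1)$ for all $4N$ curves.

Let $v$ be one of the places $v_i$. Then $E_i$ has a point of order $2$ over $K_v$, so $f$ has a root $\theta_v \in K_v$. Put $x_v := (\theta_v + y_v, 1)$ with $y_v \neq 0$ small. Then for every $j$
$$
t_j(x_v) \in y_v f'(\theta_v) \ell_j(\theta_v, 1) K_v^{\ast 2}.
$$
We choose the classes of the $y_v$ in $K_v^\ast/K_v^{\ast 2}$ uniformly and independently at random. At the other places of $\Sigma$ we fix any points $x_v$, integral at finite places, with all $t_j(x_v) \neq 0$.

Since $K_{v_i}^\ast/K_{v_i}^{\ast 2}$ has at most four elements, Lemma \ref{lParity} shows that $E_i$ satisfies the condition in $(K2)$ with probability at least $1/4$. Hence some choice works for at least $N$ curves, and we keep $N$ of them. Conditions $(K1)$ and $(K2)$ persist when further places are adjoined to $\Sigma$. At each stage below, $S_i$ denotes the current group $S_\Sigma(E_i, (t_i(x_v))_v)$.

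\subsubsection*{Creating common classes}
Let $S$ be a subspace of all the $S_i$, starting from $S = 0$. Only finitely many classes are unramified outside $\Sigma$, so Lemma \ref{lCheb} provides a prime $\fp \notin \Sigma$ of width $1$ at which all of them are trivial. By $(L4)$ there is a class $\sigma$ that is trivial on $\Sigma$, ramified at $\fp$ and unramified elsewhere.

Since $f$ has a simple root modulo $\fp$, we can choose an integral $x_\fp$ with $v_\fp(F(x_\fp)) = 1$. By $(K1)$, every $t_i(x_\fp)$ then has valuation $1$. The plane $H^1(K_\fp, M)$ contains the two distinct lines $W_\fp$ and $\cL_\fp(E_i^{t_i(x_\fp)})$. The form $q_{E_i, \fp}$ vanishes on both. By $(L1)$ their generators pair non-trivially, so $q_{E_i, \fp}$ does not vanish on the third line.

On the other hand, $q_{E_i, v}(\sigma) = 0$ for all $v \neq \fp$, and therefore also for $v = \fp$ by $(L3)$. As $\sigma$ is ramified at $\fp$, we conclude that $\res_\fp \, \sigma \in \cL_\fp(E_i^{t_i(x_\fp)})$ for \emph{every} $i$. After adjoining $\fp$ and $x_\fp$, all the $S_i$ contain $S \oplus \langle \sigma \rangle$. Repeating this step produces a common subspace $S$ of dimension $s$.

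\subsubsection*{Removing the other classes}
Suppose that $S_i \neq S$ for some $i$. By Lemma \ref{lCheb} there is a prime $\fp \notin \Sigma$ of width $1$ such that $\res_\fp$ vanishes on $S$ but not on some $\sigma' \in S_i$. Adjoin $\fp$, together with an integral $x_\fp$ at which $\ell_i$ has valuation $1$ while $F$ and the other $\ell_j$ are units. By $(L2)$, this does not change $S_j$ for $j \neq i$.

Let $\sigma$ lie in the new group $S_i$. It pairs trivially with $\sigma'$ at every place other than $\fp$, hence also at $\fp$. Since $\res_\fp \, \sigma'$ spans $W_\fp$, we get $\res_\fp \, \sigma \in W_\fp$, and then $\res_\fp \, \sigma = 0$ by $(L2)$. So the new $S_i$ is the kernel of $\res_\fp$ on the old one. It is smaller and still contains $S$. After finitely many steps $(K3)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
Take $N$ as in Theorem \ref{tSieve}. By Theorems \ref{tSuitable}, \ref{tSieve} and \ref{tAux}, for each $r$ the conclusion fails for fewer than $4N$ families. We may therefore take $C := 8N$.
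\end{proof}

\section{Proof of the corollaries}
\label{sCor}
\begin{proof}[Proof of Corollary \ref{cMain}]
By Theorem \ref{tMain} with $r = 1$ and Lemma \ref{lTorsion}, it suffices to count the families that are not flexible. Let $E : y^2 = g(x)$ lie in such a family, with $g$ monic. Let $\eta_1, \eta_2, \eta_3 \in \widetilde{L}$ be the images of the root of $g$ in $L$ under the three $K$-embeddings of $L$, and put $\lambda := (\eta_1 - \eta_3)/(\eta_2 - \eta_3)$. Since
$$
j(E) = 2^8 \frac{(\lambda^2 - \lambda + 1)^3}{\lambda^2 (1 - \lambda)^2}
$$
is integral away from $2$, both $\lambda$ and $1 - \lambda$ are units of $O_{\widetilde{L}}[1/2]$.

By Evertse \cite{Eve}, the unit equation relative to $m$ places of a field of degree $d$ has at most $3 \cdot 7^{d + 2m}$ solutions. Here $d = 6n$ and $m \leq 12n$. Two curves with the same $\lambda$ have roots related by a unique affine substitution. By uniqueness it is defined over $K$, so the curves are quadratic twists. In total we exclude at most $C + 3 \cdot 7^{30n}$ families.
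\end{proof}

\begin{proof}[Proof of Corollary \ref{cCorank}]
Take the twists from Theorem \ref{tMain} with $r = 2$. Their $2^\infty$-Selmer corank is positive and at most $2$. As $E^t(K)[2] = 0$, the Cassels--Tate pairing shows that it has the parity of $\dim \Sel(E^t/K)$. So it equals $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cIsogeny}]
Since $E[2]$ is irreducible, every curve isogenous to $E$ over $K$ is linked to it by an isogeny of odd degree, and so has the same $2$-division field. All these curves are flexible. They represent more than $C$ twist families, so Theorem \ref{tMain} applies to one of them. Isogenous curves have twists of equal rank.
\end{proof}

\end{document}
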